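\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\ric}{\mathrm{Ric}}
\newcommand{\rem}{\mathrm{Rm}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\db}{\bar\partial}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\cR}{\mathcal R}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Smooth collapsing for the K\"ahler-Ricci flow and K-semistability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study a K\"ahler-Ricci flow on a compact K\"ahler manifold which collapses in finite time along a Fano fibration. We prove that the metrics converge in $C^\infty$ near a smooth fibre if and only if that fibre is K-semistable. The limit is then a smooth K\"ahler metric on the base. We also prove that the limit is smooth wherever the fibration is locally trivial, whatever the fibre. In particular, on threefolds the limit is always smooth away from the singular fibres. Nothing is assumed about the curvature or the initial metric. The proofs use a complex Hessian estimate for the heat equation along the flow and a count of plurianticanonical sections.
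\end{abstract}

\section{Introduction}

A basic question about the K\"ahler-Ricci flow is when weak convergence to a limit improves to smooth convergence. Let $M$ be a compact K\"ahler manifold of complex dimension $n\ge2$, and let
\begin{equation}\label{eq-kr}
\frac{\partial}{\partial t}\omega=-\ric(\omega),\qquad \omega(0)=\omega_0,
\end{equation}
have finite maximal time $T$. We scale so that $T=1$ and write $\tau=1-t=e^{-s}$.

When $[\omega_0]=2\pi c_1(M)$, the metrics $\omega/\tau$ form the normalized flow on a Fano manifold. Perelman bounded their scalar curvature and diameter (see \cite{SeT}). Sesum \cite{Se} showed that for $n\ge3$ the whole curvature tensor is bounded, provided the Ricci curvature and $\int|\rem|^n$ are. In general the limits are singular solitons (\cite{B1}, \cite{CW}), and they are Einstein exactly when $M$ is K-semistable (see \cite{DS}).

For an arbitrary initial class, the base point free theorem (of Kawamata in the rational case, and of Hacon and Xie \cite{HX} in general) gives a holomorphic map with connected fibres onto a normal compact K\"ahler space,
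$$\Phi:M\to Y,\qquad [\omega_0]-2\pi c_1(M)=[\theta],$$
where $\theta$ is the pullback of a K\"ahler form on $Y$. We put $k=\dim Y$, $d=n-k$, $M_y=\Phi^{-1}(y)$ and $M_U=\Phi^{-1}(U)$. If $d=0$, the flow converges smoothly to a K\"ahler metric precisely off the exceptional set of $\Phi$, by Collins and Tosatti \cite{CT}. If $d>0$, the volume tends to zero. In this case it has long been expected that, away from the singular fibres, the flow converges to a K\"ahler metric on $Y$ (see \cite{T2}, \cite{ST}, \cite{TZ}).

\begin{definition}
We call $y\in Y$ a \emph{regular value} if $Y$ is smooth at $y$ and $\Phi$ is a submersion along $M_y$. The fibre $M_y$ is then a Fano manifold. The set of regular values is denoted by $Y^\circ$.
\end{definition}

For flows that collapse at infinite time, with Calabi-Yau fibres, smooth convergence away from the singular fibres is a theorem of Hein, Lee and Tosatti \cite{HLT}. At a finite time, Gromov-Hausdorff limits were first obtained for Hirzebruch surfaces with symmetry \cite{SW} and for projective bundles \cite{SSW}. Recently it was shown that collapsing singularities on surfaces are of Type I (\cite{CCHZ}, \cite{XZ}), and blow-up limits on Fano bundles were studied in \cite{JS3}. For every solution of (\ref{eq-kr}) as above we have the following estimates, due to Jian and Song (\cite{JS1}; \cite[Propositions 2.1, 3.1 and Section 1.2]{JS2}):
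\begin{enumerate}
\item[(J1)] $-C\le R\le C/\tau$;
\item[(J2)] $C^{-1}\theta\le\omega(t)\le C\tau^{-N}\omega_0$;
\item[(J3)] $d_t(p,q)\to d_T(\Phi(p),\Phi(q))$ uniformly, where $d_T$ is a metric inducing the topology of $Y$.
\end{enumerate}

Over a small open set $U\subset Y$ the form $\theta$ has a potential, so $M_U$ carries a volume form $\Omega$ with $\ric(\Omega)=\omega_0$. There the flow becomes
\begin{equation}\label{eq-ma}
\omega=\tau\omega_0+\ddb v,\qquad \dot v=\log\frac{\omega^n}{\tau^d\Omega}.
\end{equation}
By (J1), $\ddot v=d/\tau-R=O(1/\tau)$. Hence $v$ converges uniformly to a function $v_T$, and
\begin{equation}\label{eq-phi}
|\dot v|\le C(s+1),\qquad |\varphi+\dot v|\le C,\qquad\mbox{where }\varphi:=(v-v_T)/\tau .
\end{equation}
Being plurisubharmonic, $v_T$ is constant on the fibres. It is the local potential of the limit current $\omega_T$ on $Y$.

Our main result determines the smooth fibres near which the convergence is smooth. Unlike at infinite time, there is an algebraic obstruction, and it is the only one.

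\begin{theorem}\label{thm-main}
Assume $0<k<n$ and let $y\in Y^\circ$. The following are equivalent.
\begin{enumerate}
\item[(a)] The Fano manifold $M_y$ is K-semistable.
\item[(b)] For some neighbourhood $U$ of $y$, the forms $\omega(t)$, $0\le t<1$, are bounded in $C^j(M_U,\omega_0)$ for every $j$.
\item[(c)] On some neighbourhood $U$ of $y$, $\omega_T$ is a smooth K\"ahler metric, and for every $j$ and $\epsilon>0$,
$$\|\omega(t)-\Phi^*\omega_T\|_{C^j(M_U,\omega_0)}\le C_{j,\epsilon}\,\tau^{1-\epsilon}.$$
\end{enumerate}
If they hold, then on a neighbourhood of $M_y$ we have, for every $\epsilon>0$,
\begin{equation}\label{eq-equiv}
C_\epsilon^{-1}\tau^{\epsilon}(\theta+\tau\omega_0)\le\omega(t)\le C_\epsilon\tau^{-\epsilon}(\theta+\tau\omega_0),\qquad |\rem|\le C_\epsilon\tau^{-1-\epsilon}.
\end{equation}
\end{theorem}

The limit can be smooth even when the convergence is not. The next theorem needs no stability, and it allows $d=0$.

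\begin{theorem}\label{thm-product}
Suppose that over an open set of $Y$ the map $\Phi$ is a product $\mathrm{id}\times\Phi':D\times M'\to D\times Y'$, where $D$ is a polydisc. Then $\omega_T$ restricts to a smooth K\"ahler metric on every slice $D\times\{y'\}$. In particular, $\omega_T$ is a smooth K\"ahler metric on any open subset of $Y^\circ$ over which $\Phi$ is a holomorphic fibre bundle.
\end{theorem}

This applies, for instance, to the centre of a smooth blow-down. By Tian \cite{T1}, a Fano manifold of dimension at most two is K\"ahler-Einstein, hence K-semistable, unless it is the blow-up of $\mathbb{CP}^2$ at one or two points. These two surfaces have $H^1(TM_y)=0$, so their families are locally trivial. The two theorems therefore give the following.

\begin{corollary}
If $0<k<n$ and $d\le2$, in particular for every such flow on a surface or a threefold, then $\omega_T$ is a smooth K\"ahler metric on all of $Y^\circ$.
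\end{corollary}

To our knowledge this was open even for ruled surfaces, if the initial metric has no symmetry. We do not settle the regularity of $\omega_T$ at singular fibres, or at K-unstable fibres where the family is not locally trivial.

The proofs have two main ingredients. The first is a bound on $\ddb h$, for $h$ solving the heat equation, which loses less than any power of $\tau$. It uses the one-form energy and the iteration over scales that Jian and Song \cite{JS1} applied to the Ricci potential (see also \cite{LZ}). The decay rate we need is a parabolic form of the fact that subquadratic harmonic functions on Calabi-Yau cones are pluriharmonic (see \cite{HS}). The second ingredient turns K-semistability into a bound on the volume form, by comparing the entropy of the flow with the growth of plurianticanonical sections. This comparison is suggested by \cite{DS} and by the weighted volume of Sun and Zhang \cite{SZ}.

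In section \ref{sec-reg} we prove the Hessian estimate and Theorem \ref{thm-product}. In section \ref{sec-entropy} we bound the entropy of the blow-up limits from above. Section \ref{sec-sections} contains the count of sections, and in section \ref{sec-smooth} we prove Theorem \ref{thm-main}.

\section{A regularity lemma for the heat equation along the flow}\label{sec-reg}

We write $\Delta=\tr_\omega\ddb$, $R=\tr_\omega\ric$ and $\Box=\partial_t-\Delta$. These are the Laplacian, scalar curvature and heat operator of the Ricci flow $g=2\omega(\cdot,J\cdot)$. The notation $u=O(\tau^{a-})$ means that $|u|\le C_\epsilon\tau^{a-\epsilon}$ for every $\epsilon>0$, locally uniformly in space. A function or tensor is \emph{moderate} if each of its space-time derivatives, in fixed coordinates, is locally bounded by some power of $1/\tau$.

We use the interior estimates of Sherman and Weinkove \cite{ShW}: if a K\"ahler-Ricci flow on a unit parabolic cylinder is within a factor $A$ of the Euclidean metric, then its $C^j$ norm on the half cylinder is at most $C_jA^{N_j}$. Together with (J2) and (\ref{eq-phi}), they show that $\omega$, $\omega^{-1}$ and $v$ are moderate. Our aim in this section is the following.

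\begin{proposition}\label{prop-hess}
Let $U\subset Y$ be open and let $h$ be a smooth moderate function on $M_U\times[0,1)$. If $\Box h=O(\tau^{0-})$, then $|\ddb h|_{\omega(t)}=O(\tau^{0-})$.
\end{proposition}

Let $\nu_{x,t';t}=K(x,t';\cdot,t)\,d\mathrm{vol}_{g(t)}$ be the conjugate heat kernel measure based at $(x,t')$. Its Nash entropy $\cN_{x,t'}(r^2)$ is nonincreasing in $r$, and by Perelman \cite{P} it is uniformly bounded for $r^2\le t'$. By \cite[Lemma 4.1]{JS2} and \cite[Theorem 7.2]{B2},
\begin{equation}\label{eq-gauss}
\begin{split}
\int d_t(x,\cdot)^2\,d\nu_{x,t';t}&\le C(t'-t),\\
K(x,t';z,t)&\le\frac{C}{(t'-t)^n}\exp\Big(-\frac{d_t(x,z)^2}{C(t'-t)}\Big).
\end{split}
\end{equation}
We also have $K\ge(4\pi(t'-t))^{-n}e^{-\ell}$, where $\ell$ is the reduced distance \cite{P}. For a K\"ahler form $\omega$ in dimension $n$ put $dV_\omega=\omega^n/((2\pi)^nn!)$. The compactness theorem we need is due to Bamler \cite{B3}; the algebraic structure and the completeness in (iii) are due to Hallgren and Zhang \cite[Theorems A, B and Sections 1, 2]{HZ}.

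\begin{theorem}[Bamler, Hallgren-Zhang]\label{thm-compact}
Consider parabolic rescalings of (\ref{eq-kr}), defined on $[-T_i,0]$ with $T_i\to\infty$, and conjugate heat kernels based at time $0$ whose Nash entropies converge, at every scale, to one constant $W$. A subsequence converges to a singular shrinking soliton $(Z,\omega,f)$ in the following sense.
\begin{enumerate}
\item[(i)] $Z$ is a normal quasi-projective variety, and $\omega$ is a K\"ahler metric on its smooth locus $\cR$. The metric completion of $\cR$ is $Z$, closed balls are compact, and $Z\setminus\cR$ has Minkowski codimension at least $4$.
\item[(ii)] On $\cR$, $\ric+\ddb f=\omega$, the field $X=\mathrm{Re}\,\nabla^{1,0}f$ is real holomorphic, $R\ge0$ and $R+|\partial f|^2=f-W$. The measure $\nu=e^{-f}dV_\omega$ has mass one, $f$ has finite moments, and $\int f\,d\nu=n+W$.
\item[(iii)] The flow $\gamma_s$ of $X$ is complete on $\cR$, and $JX$ generates a compact torus $\mathbb T$ of holomorphic isometries preserving $f$.
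\item[(iv)] On compact subsets of $\cR\times(-\infty,0)$ the complex structures converge smoothly, and the metrics and heat kernel measures converge smoothly to $|t|\gamma_s^*\omega$ and $\gamma_s^*\nu$, where $s=-\log|t|$.
\end{enumerate}
\end{theorem}

Norms on $\cR$ are taken with respect to $\nu$. By (i) there are compactly supported cut off functions $\eta_j\to1$ on $\cR$ with $\|d\eta_j\|_{L^3}\to0$. So $C_c^\infty(\cR)$ is dense in $W^{1,2}$, and $L=-\Delta+X$ is self-adjoint with form domain $W^{1,2}$ and form $\frac12(\|\partial F\|^2+\|\db F\|^2)$.

Being quasi-projective, $\cR$ admits a complete K\"ahler metric. By (ii), H\"ormander's theorem \cite{De} therefore applies: each $\db$-closed $L^2$ form $\alpha$ of type $(0,1)$ equals $\db F$ for a unique $F\in L^2$ orthogonal to the holomorphic $L^2$ functions, and
\begin{equation}\label{eq-horm}
\|F\|\le\|\db F\|.
\end{equation}
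If $F$ transforms by a character of $\mathbb T$, then $(X^{1,0}-X^{0,1})F=\lambda F$ for a real number $\lambda$ determined by the character.

\begin{lemma}\label{lem-weight}
Let $F$ be such a function, smooth on $\cR$, with $F,\db F\in L^2$. Then $F\in W^{1,2}$ and $\|\partial F\|^2-\|\db F\|^2=2\lambda\|F\|^2$.
\end{lemma}

\begin{proof}
Let $\psi(x)=(1+x/A)^{-2/3}$, evaluated at $x=|F|^2$, so that $\psi/3\le(x\psi)'\le\psi\le1$. We have
$$g^{i\bar j}\big(\partial_{\bar j}(\psi\bar F)\partial_iF-\partial_i(\psi\bar F)\partial_{\bar j}F\big)=(x\psi)'(|\partial F|^2-|\db F|^2).$$
Multiplying by $\eta_j^2e^{-f}$ and integrating by parts gives
$$\int\eta_j^2(x\psi)'(|\partial F|^2-|\db F|^2)\,d\nu=2\lambda\int\eta_j^2\psi|F|^2d\nu+E_j .$$
Since $\psi|F|^2\le A^{2/3}|F|^{2/3}$, H\"older's inequality gives
$$|E_j|\le C\Big(\int\eta_j^2\psi|dF|^2d\nu\Big)^{1/2}A^{1/3}\|d\eta_j\|_{L^3}\|F\|^{1/3}.$$
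Letting $j\to\infty$ we get $\int\psi|dF|^2d\nu\le C$ with $C$ independent of $A$, and $E_j\to0$. Now let $A\to\infty$.
\end{proof}

Return to $M$ and fix a base point $(x,t_1)$. For a real function $h$ define
$$D_h(r)=\inf\big\{\|\db(h+iu)\|_{L^2(\nu_{x,t_1;t_1-r^2})}\ :\ u\in C^\infty(M,\mathbb R)\big\},$$
where $h$ and the metric are taken at time $t_1-r^2$. If $\Box h=0$, evolve $u$ by the heat equation as well. Then $\alpha=\db(h+iu)$ solves the Hodge heat equation, and
\begin{equation}\label{eq-boch}
\Box|\alpha|^2=-|\nabla\alpha|^2,\qquad \Box|\alpha|\le0 .
\end{equation}
In particular, $D_h$ is then nondecreasing in $r$.

\begin{lemma}\label{lem-decay}
For every $\kappa\in(0,1/2]$ there is $\delta>0$ such that the following holds. If $r^2\le\delta t_1$ and $\cN_{x,t_1}(\delta r^2)-\cN_{x,t_1}(r^2/\delta)\le\delta$, then every real solution of $\Box h=0$ on $M\times[t_1-r^2,t_1]$ satisfies $D_h(\kappa r)\le2\kappa D_h(r)$.
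\end{lemma}

\begin{proof}
Take counterexamples with $\delta\to0$ and rescale so that $r=1$ and the base time is $0$. We get solutions $\alpha_i=\db(h_i+iu_i)$ with $L^2$ norm $1$ at time $-1$ and with $D_{h_i}(\kappa)>2\kappa$. By (\ref{eq-boch}), $\|\alpha_i(t)\|_{L^2}\le1$ and $\int_{-1}^0\|\nabla\alpha_i\|_{L^2}^2dt\le1$. By hypercontractivity \cite[Theorem 12.1]{B2}, $\|\alpha_i(t)\|_{L^4}\le1$ for $t\ge-1/3$.

By Theorem \ref{thm-compact} and parabolic regularity, a subsequence converges smoothly on $\cR\times(-1,0)$ to a limit with the same bounds, which we write as $\gamma_s^*\alpha_s$. Put $s_0=\log3$. The forms $\alpha_s$ are $\db$-closed, $\|\alpha_{s_0}\|^2\le1/3$, and
\begin{equation}\label{eq-alpha}
\partial_s\alpha_s=\db(\mathrm{div}\,\alpha_s)-\mathcal L_X\alpha_s,\qquad \mathrm{div}\,\alpha=g^{i\bar j}\nabla_i\alpha_{\bar j}.
\end{equation}

\begin{claim}\label{claim-dist}
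For $s\ge s_0$, the $L^2$ distance from $\alpha_s$ to $\{i\db u: u\in C_c^\infty(\cR,\mathbb R)\}$ is at most $e^{-(s-s_0)}\|\alpha_{s_0}\|$.
\end{claim}

\begin{proof}
Decompose $\alpha_s$ under $\mathbb T$. The components are orthogonal and satisfy the same equations and bounds. Consider one of them, and let $F_s$ be the solution of $\db F_s=\alpha_s$ given by (\ref{eq-horm}). It has the same character, so $F_s\in W^{1,2}$ by Lemma \ref{lem-weight}. Moreover
$$LF_s=-\mathrm{div}\,\alpha_s+2\alpha_s(X)+\lambda F_s$$
is in $L^2(d\nu\,ds)$ on bounded intervals in $[s_0,\infty)$, because $\alpha_s$ and $X$ are in $L^4$.

By Lemma \ref{lem-weight}, holomorphic and antiholomorphic $L^2$ functions with this character lie in $W^{1,2}$. They are eigenfunctions of $L$ with eigenvalues $\lambda$ and $-\lambda$, respectively. Hence $LF_s$ is orthogonal to the holomorphic functions. Equation (\ref{eq-alpha}) reads $\partial_s\alpha_s=-\db LF_s$, so the uniqueness in (\ref{eq-horm}) gives $F_s-F_{s_0}=-\int_{s_0}^sLF$. That is, $F_s=e^{-(s-s_0)L}F_{s_0}$.

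Write $F_s=\bar H_s+F_s'$, where $\bar H_s$ is the projection to the antiholomorphic functions. On functions orthogonal to both the holomorphic and the antiholomorphic ones we have $L\ge1$, by (\ref{eq-horm}) applied to a function and to its conjugate. By Lemma \ref{lem-weight}, $\|\db F\|^2$ is the quadratic form of $L-\lambda$. The spectral theorem now gives
$$\|\db F'_s\|\le e^{-(s-s_0)}\|\db F'_{s_0}\|\le e^{-(s-s_0)}\|\db F_{s_0}\|.$$
Finally $\db\bar H_s=i\db u$ for $u=-2\,\mathrm{Im}\,H_s\in W^{1,2}$. Summing over the characters and using the density of $C_c^\infty(\cR)$ proves the claim.
\end{proof}

A function $u\in C^\infty_c(\cR)$ can be transplanted to the approximating flows. By the $L^4$ bound and $\nu(\cR)=1$, the $L^2$ norms of $\alpha_i-i\db u$ at time $-\kappa^2$ converge to the norm of the limit. At that time $e^{-(s-s_0)}=3\kappa^2$, and the scaling of the metric multiplies norms of one-forms by $1/\kappa$. Thus $\limsup D_{h_i}(\kappa)\le\sqrt3\,\kappa$, a contradiction.
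\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-hess}]
We may assume $h$ is real. After multiplying by a cut off function and shrinking $U$, we may also assume it is defined and moderate on all of $M$. Let $x$ range over a compact subset of $M_U$, and let $t_1=1-\tau_1$ be close to $1$. By (J2) and (\ref{eq-gauss}), $\nu_{x,t_1;t}(M\setminus M_U)\le Ce^{-c/\tau}$. Therefore
$$Q:=1+\sup_{t<t_1}\|\Box h\|_{L^2(\nu_{x,t_1;t})}=O(\tau_1^{0-}).$$

Fix $\kappa$. We choose radii $r_0=\sqrt{t_1}$ and $r_{j+1}\in[\kappa r_j/2,\kappa r_j]$ as follows. On $[t_1-r_j^2,t_1]$ write $h=h'+h''$, where $\Box h'=0$ and $h''$ vanishes initially. From
$$\frac{d}{dt}\|h''\|^2=-2\|\db h''\|^2+2\langle h'',\Box h\rangle$$
we get $\|h''\|\le Qr_j^2$ and $\int\|\db h''\|^2dt\le Q^2r_j^4$. So we can pick $r_{j+1}$ with $\|\db h''\|\le2Qr_j/\kappa$ at time $t_1-r_{j+1}^2$. If Lemma \ref{lem-decay} applies at the scale $r_j$, it follows that
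$$\frac{D_h(r_{j+1})}{r_{j+1}}\le4\,\frac{D_h(r_j)}{r_j}+C_\kappa Q .$$
At the other scales the monotonicity of $D_{h'}$ gives the same inequality with $2/\kappa$ in place of $4$. Since the entropy is monotone and bounded, there are at most $C_\kappa$ such scales. Also $D_h(r_0)\le C$. Hence
\begin{equation}\label{eq-iter}
D_h(r_j)/r_j\le C_\kappa4^jQ\le C_\kappa Q\,r_j^{-\log4/\log(1/\kappa)} .
\end{equation}

Make a linear change of a fixed chart so that $\omega(x,t_1)$ is the identity. By moderation there is an $N$, independent of $\kappa$, such that on the backward parabolic cylinder of radius $\tau_1^N$ about $(x,t_1)$ the metric is within a factor $2$ of the Euclidean one, $|R|\le\tau_1^{-2N}$, and the coefficients of $\ddb h$ vary by at most $1$. Let $r$ be the first $r_j\le\tau_1^N$. The reduced distance bound gives $K\ge cr^{-2n}$ on the ball of radius $r$ at time $t_1-r^2$. For every real $u$ we have $\ddb h=\mathrm{Re}\,\big(i\partial\db(h+iu)\big)$. Integrating by parts once against a bump function on this ball yields
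$$|\ddb h|(x,t_1)\le C+CD_h(r)/r .$$
As $r\ge\kappa\tau_1^N/2$ and $\kappa$ is arbitrarily small, (\ref{eq-iter}) finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-product}]
We work locally on $Y$. Choose a volume form $\Omega'$ on $D\times M'$ invariant under translations in $D$, and put $v'=v+\tau\log(\Omega'/\Omega)$. Then
$$\omega=\tau\ric(\Omega')+\ddb v',\qquad \partial_tv'=\log\frac{\omega^n}{\tau^d\Omega'} .$$
Let $\partial^I$ denote real derivatives in $D$, with $|I|\ge1$. We have $\partial^I\omega=\ddb\,\partial^Iv'$. Differentiating the second equation shows that $\Box\partial^Iv'$ is a linear combination of traces of products of the endomorphisms $\omega^{-1}\ddb\,\partial^Jv'$ with $1\le|J|<|I|$. It is zero if $|I|=1$.

By Proposition \ref{prop-hess} and induction, $|\ddb\,\partial^Iv'|_\omega=O(\tau^{0-})$ for every $I$. Then $\partial_t\partial^Iv'=O(\tau^{0-})$ as well, so every $\partial^Iv'$ converges locally uniformly. Thus $\omega(t)$ converges smoothly on each slice $D\times\{p'\}$, $p'\in M'$, and the limit is positive by (J2).
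\end{proof}

\section{The entropy of the limiting solitons}\label{sec-entropy}

From now on $0<k<n$. The Wasserstein distance between two conjugate heat flows does not increase backwards in time \cite[Lemma 2.7]{B2}. So by (\ref{eq-gauss}), $\nu_{p,t';t}$ converges as $t'\to1$, uniformly in $p$. By (J3) the limit depends only on $y=\Phi(p)$, and it does so continuously. We write it as
$$\nu_{y,s}=e^{-f}dV,\qquad dV=dV_{\omega/\tau}.$$
Its Nash entropy $\cN_y(s)=\int f\,d\nu_{y,s}-n$ is continuous in $y$ and increases to a limit $W(y)$ as $s\to\infty$. Hence $W$ is lower semicontinuous. Theorem \ref{thm-compact} applies to these measures, by approximating them with kernels based shortly before time $1$.

For $p\in M_y$, estimate (\ref{eq-gauss}) and Perelman's Harnack inequality $\tau(2\Delta f-|\partial f|^2+R)+f\le2n$ give
\begin{equation}\label{eq-f}
f\ge\frac{d_t(p,\cdot)^2}{C\tau}-C,\qquad \tau\Box f\ge f-n .
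\end{equation}
For a fixed large $N$ and small $\tau$ we have $f\le C$ on the $\omega_0$-ball $B(p,\tau^N)$. To see this, estimate the reduced distance by (J1) and (J2), using a path which stays at $p$ on $[1-\tau/2,1)$. Since $v$ is moderate, we may also assume that $\dot v$ varies by at most $1$ on this ball. So the density $\rho=\nu_{y,s}/\Omega$ satisfies
\begin{equation}\label{eq-rho}
\rho\le Ce^{ns}\ \mbox{ on }M_U,\qquad \rho\ge ce^{ks+\dot v(p,t)}\ \mbox{ on }B(p,\tau^N).
\end{equation}

Let $V=c_1(M_y)^d/d!$ for $y\in Y^\circ$, and put $W_0=\log V-d$.

\begin{proposition}\label{prop-upper}
For every $y\in Y^\circ$ we have $W(y)\le W_0$.
\end{proposition}

\begin{proof}
Work in a coordinate ball in $Y^\circ$, with coordinates $y_a$ and a cut off function $\zeta$ equal to $1$ near the points considered. The matrix $G=(\langle\partial y_a,\partial y_b\rangle_\omega)$ is bounded by (J2). For a linear function $l$ of the $y_a$, of norm one, we have $\Box|\partial l|^2=-|\nabla\partial l|^2$, and therefore
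\begin{equation}\label{eq-G}
\Box(\zeta^2|\partial l|^2)\le-\tfrac12\zeta^2|\nabla\partial l|^2+C .
\end{equation}
So $G_y(s)=\int\zeta^2G\,d\nu_{y,s}+C\tau I$ decreases to a limit $G_y\ge0$.

We first show that the points with $G_y>0$ are dense. Otherwise, by Dini's theorem, the least eigenvalue of $G_y(s)$ tends to $0$ uniformly on some closed ball $B$. By (\ref{eq-G}), $G(p,t')\le\int\zeta^2G\,d\nu_{p,t';t}+C\tau I$. Letting $t'\to1$ and then $t\to1$, we see that $\tr\,G^{-1}\to\infty$ uniformly on $M_B$. But
$$\int_{M_B}\tr\,G^{-1}\ \omega^d\wedge\theta^k\le C\int_M\omega^{d+1}\wedge\theta^{k-1}\le C\tau^d,$$
because $[\omega]=\tau[\omega_0]+t[\theta]$ and $\theta^{k+1}=0$. This contradicts $\int_{M_B}\omega^d\wedge\theta^k=c\tau^d$.

By semicontinuity we may now assume $G_y>0$. Take a blow-up limit $Z$ of the flow with the measures $\nu_{y,s}$. The holomorphic maps $(\Phi-y)/\sqrt{\tau_i}$ subconverge to $w:\cR\to\mathbb C^k$. By (\ref{eq-G}) the scale invariant integral $\iint\zeta^2|\nabla\partial l|^2d\nu\,dt$ is finite. So $\partial w$ is parallel, with Gram matrix $G_y$.

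The dual holomorphic vector fields extend to the normal variety $Z$, and their local flows preserve $\cR$. They have bounded length, so they are complete. Hence $\cR=\mathbb C^k\times\cR'$. In unitary coordinates on $\mathbb C^k$, the soliton equation gives $f=|w-w_0|^2+f'$, where $e^{-f'}dV$ is a probability measure on $\cR'$. Compact subsets of $\cR'$ are smooth limits of subsets of $(M_y,\omega/\tau)$, so $\int_{\cR'}dV\le V$. By Jensen's inequality,
$$W(y)=k+\int_{\cR'}f'e^{-f'}dV-n\le\log V-d. \qedhere$$
\end{proof}

\section{Growth of plurianticanonical sections}\label{sec-sections}

K-semistability is an open condition in families \cite{BLX}. This applies to $\Phi$ over $Y^\circ$, which is locally pulled back from a Hilbert scheme. Let $U$ be a small coordinate ball such that all fibres over a neighbourhood of $\bar U$ are smooth and K-semistable. In this section we prove the following.

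\begin{proposition}\label{prop-volume}
On $M_U$ we have $e^{\dot v}=O(\tau^{0-})$.
\end{proposition}

Fix $y_0\in U$ and centre the coordinates there. All sections below are holomorphic near $M_{\bar U}$. Fix $m_0$ and a finite dimensional space $E$ of sections of $K_M^{-m_0}$ which embeds $M_{\bar U}$ in a projective space. The integer $m$ will be a multiple of $m_0$. Choose sections $e_a$ of $K_M^{-m}$ which restrict to a basis of $H^0(M_{y_0},K^{-m}_{M_{y_0}})$, and put
$$P_l=\mathrm{span}\{y^Ie_a:|I|\le l\},\qquad 0\le l\le m^2 .$$
Let $P$ be spanned by $P_{m^2}$ and the products of $m/m_0$ elements of $E$. Fix a Hermitian norm $\|\cdot\|_*$ on $P$.

A volume form is a Hermitian metric on $K_M^{-1}$, so we may define
$$\|\sigma\|_{y,s}^2=\int_{M_U}|\sigma|^2\nu_{y,s}^{m+1}=\int_{M_U}|\sigma|_\Omega^2\,\rho^m\,d\nu_{y,s}.$$
Denote the eigenvalues of $\|\cdot\|^2_{y,s}$ relative to $\|\cdot\|_*^2$ by $e^{-s\Lambda_j}$, where $\Lambda_1\le\Lambda_2\le\cdots$. The orders of vanishing of the nonzero elements of $P$ are bounded. So by (\ref{eq-rho}) and (\ref{eq-phi}), $|\Lambda_j|\le C_m$ for large $s$, locally uniformly in $y$.

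The entropy prevents too many of the $\Lambda_j$ from being small.

\begin{lemma}\label{lem-trace}
Let $B\subset U$ be compact, and assume that $\cN_y(s)$ converges to a constant $W$ uniformly on $B$. Let $\epsilon>0$. If $m$ is large, and $s$ is large depending on $m$, then for all $y\in B$,
$$\sum_je^{-\Lambda_j/m}\le(e^{n+W}+\epsilon)m^n .$$
\end{lemma}

\begin{proof}
Let $\{\sigma_j\}$ be an orthonormal basis of $P$ for $\|\cdot\|_{y,s}$, and put $\mathcal T(y,s)=\sum_j\|\sigma_j\|^2_{y,s+1/m}$.

\begin{claim}\label{claim-dom}
There is a constant $C$, independent of $m$, such that for $s$ large depending on $m$ we have $\sum_j|\sigma_j|^2\nu_{y,s+1/m}^m\le Cm^n$ on $M_U$.
\end{claim}

\begin{proof}
It is enough to bound $|\sigma|^2\nu^m_{y,s+1/m}$ for $\sigma\in P$ with $\|\sigma\|_{y,s}=1$. For $s'\in[s,s+1/m]$ put $b=m(s'-s)$ and
$$u=|\sigma|^2(dV)^me^{-(m+1-b)f}.$$
Away from the zeros of $\sigma$ we have $\tau\Box\log(|\sigma|^2(dV)^m)=mn$. By (\ref{eq-f}),
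$$\tau\Box\log u\le mn+mf-(m+1-b)(f-n)\le(2m+1)n-(1-b)f\le Cm .$$
So $e^{-Cb}u$ is a subsolution of the heat equation. Near $\partial M_U$ we have $f\ge c/\tau-C$, while $|\sigma|^2(dV)^m$ is bounded by a power of $1/\tau$. Hence for large $s$ the function $(e^{-Cb}u-1)_+$ extends by zero to a subsolution on $M$.

Initially $\int_{M_U}u\,dV=1$. By (\ref{eq-gauss}), the heat kernel measures over this time interval are at most $Cm^ndV$. So $u\le Cm^n$ at the final time, where $u=|\sigma|^2\nu_{y,s+1/m}^m$.
\end{proof}

Next we show that
\begin{equation}\label{eq-T}
\limsup_{m\to\infty}\ \limsup_{s\to\infty}\ \sup_{y\in B}\ m^{-n}\mathcal T(y,s)\le e^{n+W}.
\end{equation}
Take $m_i\to\infty$, $y_i\in B$, and $s_i\to\infty$ so large that Claim \ref{claim-dom} holds. By our assumption on the entropy, the rescaled flows subconverge as in Theorem \ref{thm-compact}. Let $A\subset\cR$ be a compact domain. By the claim, the complement of $A$ contributes at most $C(1-\nu(A))+o(1)$ to $m_i^{-n}\mathcal T$.

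Near $A$, the curvature of the Hermitian metric $\nu_{y_i,s_i}$ converges smoothly to $\ric+\ddb f=\omega$. The usual local bound for Bergman kernels, which is the mean value inequality on balls of radius $m_i^{-1/2}\log m_i$, gives
$$\sum_j|\sigma_j|^2\nu_{y_i,s_i}^{m_i+1}\le(1+o(1))\,m_i^n\,dV\quad\mbox{on }A.$$
Moreover $\mathcal L_X\nu=(\Delta f-|\partial f|^2)\nu=(n+W-f)\nu$, so on $A$,
$$\big(\nu_{y_i,s_i+1/m_i}/\nu_{y_i,s_i}\big)^{m_i+1}\to e^{n+W-f}.$$
Thus $A$ contributes at most $e^{n+W}+o(1)$. Letting $A$ exhaust $\cR$ proves (\ref{eq-T}).

Now fix a large $m$. The number $\mathcal T(y,s)$ is the squared Hilbert-Schmidt norm of the identity map from $(P,\|\cdot\|_{y,s})$ to $(P,\|\cdot\|_{y,s+1/m})$. Write $s=s_0+q/m$, with $q$ an integer and $s_0$ in a fixed unit interval beyond whose left end $\mathcal T\le(e^{n+W}+\epsilon/2)m^n$. By H\"older's inequality for Schatten norms, which holds for all positive exponents, the singular values $\mu_j$ of the composition of these $q$ maps satisfy
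$$\sum_j\mu_j^{2/q}\le(e^{n+W}+\epsilon/2)m^n.$$
Since $\mu_j^2$ is within a factor $C_m$ of $e^{-s\Lambda_j}$, and $|\Lambda_j|\le C_m$, the lemma follows for large $s$.
\end{proof}

K-semistability gives a bound in the opposite direction. List the sections $y^Ie_a\in P_{m^2}$ in order of increasing $|I|$. To the $j$-th one attach the numbers
$$x_j=|I|/m-k,\qquad c_j=e^{-x_j},$$
and put $|c|=\sum c_j$. Since $h^0(M_{y_0},K^{-m})\sim Vm^d$, as $m\to\infty$ we have
\begin{equation}\label{eq-model}
m^{-n}|c|\to Ve^k=e^{n+W_0},\qquad a_m:=\frac1{|c|}\sum c_j\frac{I_1}{m}\to1,\qquad\frac1{|c|}\sum c_jx_j\to0 .
\end{equation}
Sums involving $c_j$ run over $j\le\dim P_{m^2}$.

\begin{lemma}\label{lem-delta}
Let $\epsilon>0$. For every large $m$ there is a neighbourhood of $y_0$ on which $\sum c_j\Lambda_j\le\epsilon m|c|$, for all sufficiently large $s$.
\end{lemma}

\begin{proof}
Let $N_l=\dim P_l$. Since $c_j$ is a decreasing function of $|I|$, there are $b_l>0$ with $c_j=\sum_{l:N_l\ge j}b_l$. Then $\sum b_lN_l=|c|$. Given a basis $\{\sigma_{l,j}\}_j$ of each $P_l$, put
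$$\Xi=\prod_{l,j}|\sigma_{l,j}|_\Omega^{2b_l/(m|c|)} .$$
Choose $\beta<1$ with $n(1-\beta)<\beta\epsilon/2$.

\begin{claim}\label{claim-klt}
If $m$ is large, there is a neighbourhood $U'\subset U$ of $y_0$ such that $\int_{M_{U'}}\Xi^{-\beta}\Omega\le C_m$ for all choices of $\|\cdot\|_*$-orthonormal bases.
\end{claim}

\begin{proof}
A divisor of $m$-basis type on $M_{y_0}$ is $1/m$ times the average of the divisors of a basis of $H^0(M_{y_0},K^{-m})$. Let $\delta_m$ be the infimum of their log canonical thresholds. By \cite{FO} and \cite{BJ}, K-semistability is equivalent to $\lim\delta_m\ge1$. Take $m$ so large that $\beta<\delta_m$ and $\beta a_m<1$. We pass from the fibre to $M$ along a flag, as in \cite{AZ}.

The leading term of $\sigma=\sum y^I\sigma_I$, with $\sigma_I\in\mathrm{span}\{e_a\}$, is the nonzero term whose index $I$ is lexicographically least. Suppose first that for each $l$ the leading terms of the $\sigma_{l,j}$ form a basis of $P_l$. Divide $\Xi$ by $|y_1|^{2a_m}$ and restrict to $y_1=0$, then divide by $|y_2|^{2a_m}$ and restrict to $y_2=0$, and so on. We end with a function on $M_{y_0}$ whose divisor is a convex combination of divisors of $m$-basis type. Its power $-\beta$ is integrable.

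By the Ohsawa-Takegoshi theorem (see \cite[Section 2]{DK}), if $\psi$ is plurisubharmonic and $e^{-\psi}$ is locally integrable on $\{y_a=0\}$, then $e^{-\psi}|y_a|^{-2\beta a_m}$ is integrable near that hypersurface. Applying this $k$ times shows that $\Xi^{-\beta}$ is integrable near $M_{y_0}$.

Now let the bases be arbitrary. Let $\Gamma$ be a prime divisor on a log resolution of $\Xi$, with centre meeting $M_{y_0}$. Order each basis so that $\ord_\Gamma\sigma_{l,j}$ is nondecreasing in $j$. By Gaussian elimination there are $\sigma'_{l,j}\in\mathrm{span}\{\sigma_{l,i}:i\ge j\}$ whose leading terms form a basis, and $\ord_\Gamma\sigma'_{l,j}\ge\ord_\Gamma\sigma_{l,j}$. By the first case, $\beta$ times the multiplicity along $\Gamma$ of the divisor of $\Xi$ is less than the log discrepancy of $\Gamma$. So $\Xi^{-\beta}$ is again integrable near $M_{y_0}$.

The orthonormal bases form a compact set. Hence the neighbourhood and the bound can be taken uniform, by the semicontinuity theorem \cite[Theorem 0.2]{DK}.
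\end{proof}

Choose the bases to be orthogonal for $\|\cdot\|_{y,s}$ as well, ordered by decreasing norm. By the min-max principle, $\|\sigma_{l,j}\|_{y,s}^2\le e^{-s\Lambda_j}$. H\"older's inequality gives
\begin{equation}\label{eq-holder}
\int_{M_U}(\Xi\rho)^m\,d\nu_{y,s}\le\exp\Big(-\frac{s}{|c|}\sum c_j\Lambda_j\Big).
\end{equation}
On the other hand, by Claim \ref{claim-klt} and (\ref{eq-rho}),
$$\nu_{y,s}\big(M_{U'}\cap\{\Xi\rho<e^{-\epsilon s/2}\}\big)\le e^{-\beta\epsilon s/2}\int_{M_{U'}}\Xi^{-\beta}\rho^{1-\beta}\,\Omega\to0 .$$
Also $\nu_{y,s}(M_{U'})\to1$, uniformly for $y$ near $y_0$. So for large $s$ the left side of (\ref{eq-holder}) is at least $\frac12e^{-m\epsilon s/2}$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-volume}]
Put $z_j=\Lambda_j/m-x_j$, and let $B\ni y_0$ and $W$ be as in Lemma \ref{lem-trace}. Let $\epsilon>0$. By the two lemmas and (\ref{eq-model}), for every large $m$ we have
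\begin{equation}\label{eq-gap}
0\le\frac1{|c|}\sum c_j\big(e^{-z_j}-1+z_j\big)\le e^{W-W_0}-1+\epsilon
\end{equation}
for all $y\in B$ near $y_0$ and all large $s$.

Taking $B=\{y_0\}$ we get $W(y_0)\ge W_0$. Since $y_0$ was arbitrary, Proposition \ref{prop-upper} gives $W\equiv W_0$ on $U$. By Dini's theorem, $\cN_y(s)\to W_0$ locally uniformly. So (\ref{eq-gap}) holds on a full neighbourhood of $y_0$, with right hand side $\epsilon$.

Let $\eta>0$ be small. Suppose that $\dot v(p,t)\ge\eta s$ at a point $p$ with $y=\Phi(p)$ in this neighbourhood. Choose $\sigma_0,\dots,\sigma_n\in E$ so that $\sigma_0(p)\neq0$ and $w_i=\sigma_i/\sigma_0$ are coordinates centred at $p$, with bounds uniform in $p$. Consider the sections $\sigma=\sigma_0^{m/m_0}q(w)\in P$, where $q$ is a polynomial of degree at most $\eta m/(8N)$. They form a space of dimension at least $c(\eta)m^n$. Integrating over $B(p,\tau^N)$ and using (\ref{eq-rho}),
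$$\|\sigma\|_{y,s}^2\ge C_m^{-1}\exp\big(m(k+\eta)s-m\eta s/4-2nNs\big)\|\sigma\|_*^2 .$$
If $m$ and then $s$ are large, the min-max principle gives $\Lambda_j/m\le-k-\eta/2$ for $j\le c(\eta)m^n$. For these $j$ we have $-k\le x_j\le C$, so $z_j\le-\eta/2$ and $c_j\ge e^{-C}$. Hence the middle term of (\ref{eq-gap}) is at least a constant $c'(\eta)>0$, which does not depend on $m$ or $\epsilon$.

Choosing $\epsilon<c'(\eta)$ gives a contradiction. Thus, for each $\eta$, every point of $U$ has a neighbourhood over which $\dot v\le\eta s$ for all large $s$. The proposition follows by compactness.
\end{proof}

\section{Smoothing property over K-semistable fibres}\label{sec-smooth}

In this section $U\subset Y^\circ$ is a coordinate ball. We first show that a bound on the volume form controls the whole metric.

\begin{lemma}\label{lem-c2}
If $e^{\dot v}=O(\tau^{0-})$ on $M_U$, then $|\dot v|+|\varphi|=o(s)$ and (\ref{eq-equiv}) hold, locally uniformly on $M_U$.
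\end{lemma}

\begin{proof}
By (\ref{eq-phi}), $\varphi\ge-o(s)$. By (J2), $\omega^n\ge c\,\omega^d\wedge\theta^k$. Integrating over a fibre gives
$$c\le\int_{M_y}e^{\dot v}\omega_0^d\le C\int_{M_y}e^{-\varphi}\omega_0^d.$$
On $M_y$ the function $\varphi$ is $\omega_0$-plurisubharmonic. By the H\"ormander-Tian estimate there is $a\in(0,1)$ with $\int_{M_y}e^{-a(\varphi-\sup\varphi)}\omega_0^d\le C$, locally uniformly in $y$. Hence $a\sup_{M_y}\varphi\le-(1-a)\inf_{M_y}\varphi+C$. This and (\ref{eq-phi}) prove the first assertion.

The parabolic Schwarz lemma gives $\Box\log\tr_\omega\omega_0\le C_0\tr_\omega\omega_0$, and (\ref{eq-ma}) gives $\Box\dot v=d/\tau-\tr_\omega\omega_0$. Let $\zeta$ be a cut off function on $U$ and put
$$H=\log(\zeta^2\tau\,\tr_\omega\omega_0)+(C_0+1)\dot v .$$
By (J2), $\Box H\le-\tr_\omega\omega_0+C/(\tau\zeta^2)$. At a maximum of $H$ over $[0,t]$ we thus have $\zeta^2\tau\,\tr_\omega\omega_0\le C$. Since $\dot v=o(s)$, it follows that $\tau\,\tr_\omega\omega_0=O(\tau^{0-})$. With (J2) this is the lower bound in (\ref{eq-equiv}), and the upper bound follows from the bound on the volume form.

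Take holomorphic charts $(y,z)$ in which $\Phi$ is the projection to $y$. At time $t_1=1-\tau_1$, rescale the flow parabolically by $1/\tau_1$ and use the coordinates $(y/\sqrt{\tau_1},z)$. By \cite{ShW}, all derivatives of the rescaled metric in these coordinates are $O(\tau_1^{0-})$. This gives the curvature bound.
\end{proof}

Assume the hypothesis of Lemma \ref{lem-c2}. Let $\partial_y$ and $\partial_z$ stand for real derivatives in such charts. Let $\cS$ be the algebra of functions which are $O(\tau^{0-})$ together with all their iterated derivatives by $\partial_z$, $\sqrt\tau\,\partial_y$ and $\tau\partial_t$. It does not depend on the chart. Let $\mathbf g$ be the matrix of $\omega/\tau$ in the frame $(\sqrt\tau\,\partial/\partial y_a,\ \partial/\partial z_b)$. The last step of the proof shows that $\mathbf g$ and $\mathbf g^{-1}$ have entries in $\cS$. In particular $\Box(\tau\cS)\subset\cS$.

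Call a function $h$ \emph{good} if
$$\partial_zh\in\tau\cS,\qquad \frac{\partial^2h}{\partial y_a\partial\bar y_b}\in\cS,\qquad\partial_th\in\cS .$$
Elements of $\tau\cS$ are good. If $h$ is good, the matrix of $\tau^{-1}\ddb h$ in the above frame has entries in $\cS$.

\begin{lemma}\label{lem-good}
A real moderate function $h$ on $M_U\times[0,1)$ with $\Box h\in\cS$ is good.
\end{lemma}

\begin{proof}
By Proposition \ref{prop-hess} and (\ref{eq-equiv}), both $|\ddb h|_{\theta+\tau\omega_0}$ and $\partial_th$ are $O(\tau^{0-})$. By Green's formula on $(M_y,\omega_0)$, the oscillation of $h$ on each fibre is $O(\tau^{1-})$.

Fix $t_1=1-\tau_1$ and a ball $B\subset U$ of radius $\sqrt{\tau_1}$. Restrict $h(\cdot,t_1)$ to a holomorphic section $z=\mathrm{const}$ over the doubled ball. The local $\partial\db$-lemma with supremum bounds gives a pluriharmonic function $l$ on $B$ which differs from this restriction by $O(\tau_1^{1-})$. It follows that $h-l=O(\tau_1^{1-})$ on $M_B\times[t_1-\tau_1,t_1]$.

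Since $\Box(h-l)=\Box h$, we can apply the interior Schauder estimates in the rescaled coordinates. Their constants depend polynomially on the bounds for $\mathbf g$, $\mathbf g^{-1}$ and their derivatives. So all rescaled derivatives of $h-l$ are $O(\tau_1^{1-})$ over the centre of $B$, at time $t_1$. The three operators in the definition of a good function annihilate $l$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Assume (a). By Proposition \ref{prop-volume}, Lemma \ref{lem-c2} applies over a ball $U$ about $y$, which proves (\ref{eq-equiv}). In a chart, equation (\ref{eq-ma}) has the form
\begin{equation}\label{eq-chart}
\dot v=\log\det\mathbf g+\psi(y,z),
\end{equation}
with $\psi$ smooth. We show by induction on $|I|$ that $\partial_y^Iv$ is good in every chart. For $I=0$ this is Lemma \ref{lem-good}, since $\Box v=\dot v-n+\tau\,\tr_\omega\omega_0\in\cS$.

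Suppose it is known for all $|J|<|I|$. Then $\partial_y^J\mathbf g\in\cS$ for these $J$. Apply $\partial_y^I$ to (\ref{eq-chart}). The part of $\tr(\mathbf g^{-1}\partial_y^I\mathbf g)$ which involves $v$ is $\Delta\partial_y^Iv$, and all other terms lie in $\cS$. So $\Box\partial_y^Iv\in\cS$.

To obtain a globally defined function, lift the coordinate fields of $U$ to smooth time independent vector fields on $M_U$. Let $h$ be obtained from $v$ by applying the lifts that correspond to $\partial_y^I$, in some order. In a chart each lift differs from $\partial_y$ by a vertical field. So $h-\partial_y^Iv$ is a combination, with smooth coefficients, of terms $\partial_z^A\partial_y^Jv$ with $|A|\ge1$ and $|J|<|I|$. By the induction hypothesis it lies in $\tau\cS$. Hence $\Box h\in\cS$. By Lemma \ref{lem-good}, $h$ is good, and therefore so is $\partial_y^Iv$.

We conclude that $\partial_z^A\partial_y^I\dot v=O(\tau^{0-})$ for all $A$ and $I$. Integrating in time gives (b).

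Assume (b). By elliptic estimates $v$ is locally bounded in every $C^j$, so $v_T$ is smooth. By (\ref{eq-phi}), $|v-v_T|\le C\tau(s+1)$. Interpolation gives $v-v_T=O(\tau^{1-})$ in every $C^j$. Since $\omega_T$ is positive by (J2), we obtain (c).

Finally assume (c). Write $\omega=\Phi^*\omega_T+\tau\omega_\varphi$, where $\omega_\varphi=\omega_0+\ddb\varphi=O(\tau^{0-})$. Then
$$e^{\dot v}\Omega=\tau^{-d}\omega^n=\binom nk\Phi^*\omega_T^k\wedge\omega_\varphi^d+O(\tau^{1-}).$$
In particular $e^{\dot v}=O(\tau^{0-})$, so $|\dot v|+|\varphi|=o(s)$ by Lemma \ref{lem-c2}. Define a volume form $\Omega_y$ on $M_y$ by $\Omega=\binom nk\Phi^*\omega_T^k\wedge\Omega_y$. Its Ricci form is $\omega_0|_{M_y}$. Since $\partial_s\varphi=\dot v+\varphi$, on $M_y$ we get
\begin{equation}\label{eq-fibre}
\partial_s\varphi=\log\frac{\omega_\varphi^d}{\Omega_y}+\varphi+O(e^{-s/2}).
\end{equation}
This is the normalized flow on the Fano manifold $M_y$, up to an exponentially small error.

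Let $\mu$ and $\mu'$ be the probability measures on $M_y$ proportional to $e^{-\varphi}\Omega_y$ and $\omega_\varphi^d$. The Ding functional has differential $\mu-\mu'$, so $|\mathrm{Ding}(\varphi)|\le2\sup|\varphi|+C=o(s)$. By (\ref{eq-fibre}),
$$\frac{d}{ds}\mathrm{Ding}(\varphi)=-\int\log\frac{\mu}{\mu'}\,d\mu-\int\log\frac{\mu'}{\mu}\,d\mu'+O(e^{-s/2}).$$
Both integrals are nonnegative, so the first one tends to zero along a sequence of times. It is the $H$-functional of the K\"ahler metric $\omega_\varphi\in2\pi c_1(M_y)$. A Fano manifold on which the $H$-functional has infimum zero is K-semistable (\cite{DS}, building on \cite{Be}). This proves (a).
\end{proof}

\begin{thebibliography}{CCHZ}

\bibitem[AZ]{AZ} H. Abban, Z. Zhuang, \emph{K-stability of Fano varieties via admissible flags}, Forum Math. Pi 10 (2022).

\bibitem[B1]{B1} R. Bamler, \emph{Convergence of Ricci flows with bounded scalar curvature}, Ann. of Math. 188 (2018).

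\bibitem[B2]{B2} R. Bamler, \emph{Entropy and heat kernel bounds on a Ricci flow background}, arXiv:2008.07093.

\bibitem[B3]{B3} R. Bamler, \emph{Structure theory of non-collapsed limits of Ricci flows}, arXiv:2009.03243.

\bibitem[Be]{Be} R. Berman, \emph{K-polystability of $\mathbb Q$-Fano varieties admitting K\"ahler-Einstein metrics}, Invent. Math. 203 (2016).

\bibitem[BJ]{BJ} H. Blum, M. Jonsson, \emph{Thresholds, valuations, and K-stability}, Adv. Math. 365 (2020).

\bibitem[BLX]{BLX} H. Blum, Y. Liu, C. Xu, \emph{Openness of K-semistability for Fano varieties}, Duke Math. J. 171 (2022).

\bibitem[CW]{CW} X. Chen, B. Wang, \emph{Space of Ricci flows (II), Part B}, J. Differential Geom. 116 (2020).

\bibitem[CCHZ]{CCHZ} C. Cifarelli, R. Conlon, M. Hallgren, J. Zhang, \emph{Finite time singularities of the Ricci flow on compact K\"ahler surfaces are of Type I}, arXiv:2609.16733.

\bibitem[CT]{CT} T. Collins, V. Tosatti, \emph{K\"ahler currents and null loci}, Invent. Math. 202 (2015).

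\bibitem[De]{De} J.-P. Demailly, \emph{Estimations $L^2$ pour l'op\'erateur $\bar\partial$ d'un fibr\'e vectoriel holomorphe semi-positif au-dessus d'une vari\'et\'e k\"ahl\'erienne compl\`ete}, Ann. Sci. \'Ecole Norm. Sup. 15 (1982).

\bibitem[DK]{DK} J.-P. Demailly, J. Koll\'ar, \emph{Semi-continuity of complex singularity exponents and K\"ahler-Einstein metrics on Fano orbifolds}, Ann. Sci. \'Ecole Norm. Sup. 34 (2001).

\bibitem[DS]{DS} R. Dervan, G. Sz\'ekelyhidi, \emph{The K\"ahler-Ricci flow and optimal degenerations}, J. Differential Geom. 116 (2020).

\bibitem[FO]{FO} K. Fujita, Y. Odaka, \emph{On the K-stability of Fano varieties and anticanonical divisors}, Tohoku Math. J. 70 (2018).

\bibitem[HX]{HX} C. Hacon, L. Xie, preprint on the transcendental base-point-free theorem, Theorem 1.4; used in the form stated in \cite[Section 1]{JS2}.

\bibitem[HZ]{HZ} M. Hallgren, J. Zhang, \emph{Singular K\"ahler-Ricci shrinkers and polarized Fano fibrations}, arXiv:2605.25213.

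\bibitem[HLT]{HLT} H.-J. Hein, M.-C. Lee, V. Tosatti, \emph{Collapsing immortal K\"ahler-Ricci flows}, Forum Math. Pi 13 (2025).

\bibitem[HS]{HS} H.-J. Hein, S. Sun, \emph{Calabi-Yau manifolds with isolated conical singularities}, Publ. Math. IH\'ES 126 (2017).

\bibitem[JS1]{JS1} W. Jian, J. Song, \emph{Type I estimates for the K\"ahler-Ricci flow I}, arXiv:2609.39620.

\bibitem[JS2]{JS2} W. Jian, J. Song, \emph{Type I estimates for the K\"ahler-Ricci flow II}, arXiv:2610.22941.

\bibitem[JS3]{JS3} W. Jian, J. Song, \emph{Finite-time singularities of the K\"ahler-Ricci flow on Fano bundles}, I and II, arXiv:2609.02878, arXiv:2609.20513.

\bibitem[LZ]{LZ} Y. Li, J. Zhang, \emph{Scalar curvature bounds and tangent cones for K\"ahler-Ricci shrinkers}, arXiv:2610.05643.

\bibitem[P]{P} G. Perelman, \emph{The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.

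\bibitem[Se]{Se} N. Sesum, \emph{Compactness results for the K\"ahler-Ricci flow}, arXiv preprint, 2007.

\bibitem[SeT]{SeT} N. Sesum, G. Tian, \emph{Bounding scalar curvature and diameter along the K\"ahler Ricci flow (after Perelman)}, J. Inst. Math. Jussieu 7 (2008).

\bibitem[ShW]{ShW} M. Sherman, B. Weinkove, \emph{Interior derivative estimates for the K\"ahler-Ricci flow}, Pacific J. Math. 257 (2012).

\bibitem[SSW]{SSW} J. Song, G. Sz\'ekelyhidi, B. Weinkove, \emph{The K\"ahler-Ricci flow on projective bundles}, Int. Math. Res. Not. (2013).

\bibitem[ST]{ST} J. Song, G. Tian, \emph{The K\"ahler-Ricci flow through singularities}, Invent. Math. 207 (2017).

\bibitem[SW]{SW} J. Song, B. Weinkove, \emph{The K\"ahler-Ricci flow on Hirzebruch surfaces}, J. Reine Angew. Math. 659 (2011).

\bibitem[SZ]{SZ} S. Sun, J. Zhang, \emph{K\"ahler-Ricci shrinkers and Fano fibrations}, arXiv:2410.09661.

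\bibitem[T1]{T1} G. Tian, \emph{On Calabi's conjecture for complex surfaces with positive first Chern class}, Invent. Math. 101 (1990).

\bibitem[T2]{T2} G. Tian, \emph{New results and problems on K\"ahler-Ricci flow}, Ast\'erisque 322 (2008).

\bibitem[TZ]{TZ} V. Tosatti, Y. Zhang, \emph{Finite time collapsing of the K\"ahler-Ricci flow on threefolds}, Ann. Sc. Norm. Super. Pisa 18 (2018).

\bibitem[XZ]{XZ} T. Xu, Z. Zhang, \emph{Collapsed finite time singularities of the K\"ahler-Ricci flow on complex surfaces are of Type I}, arXiv:2609.18834.

\end{thebibliography}

\end{document}
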